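\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pat}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Th}{Th}

\begin{document}

\title[Free-by-cyclic groups and conjugacy in $\Out(F_n)$]
{Isomorphisms of free-by-cyclic groups and the conjugacy problem in
$\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

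\begin{abstract}
We solve the conjugacy problem in $\Out(F_n)$ and in $\Aut(F_n)$, and the
isomorphism problem for the groups $F_n\rtimes\Z$. The algorithms descend
through a hierarchy of canonical $G$--trees. At each level, all that is
needed to assemble isomorphisms of vertex groups is recorded by one coset
in a polycyclic group. Rigid vertex groups are treated by an effective form
of the Bestvina--Paulin argument, which uses neither equations nor Dehn
fillings.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

Whitehead's algorithm \cite{W} recognizes the orbits of $\Aut(F_n)$ in the
free group $F_n$. One level up is the problem of recognizing conjugacy
classes in $\Out(F_n)$. This is an isomorphism problem: two outer
automorphisms are conjugate exactly when their mapping tori $F_n\rtimes\Z$
admit an isomorphism commuting with the projections to $\Z$.

Since Sela's work \cite{S}, the standard approach to such problems has been
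to compare JSJ decompositions. A difficulty is that these are not unique,
but fill out a deformation space of $G$--trees \cite{F}. Clay and Forester
\cite{CF} extended Whitehead moves to deformation spaces and found three
kinds of moves connecting all reduced trees. Their theorem does not bound
the number of moves, and so it does not yield an algorithm. Even when there
is a preferred tree, one must still decide which isomorphisms of vertex
groups fit together. In this paper we overcome both difficulties for
\emph{free-by-cyclic groups}, meaning the groups $F_n\rtimes\Z$ with $n$
finite.

\begin{theorem}\label{th:main}
There are algorithms that decide
\begin{enumerate}
\item whether two given elements of $\Out(F_n)$ are conjugate, and
\item whether two given free-by-cyclic groups are isomorphic.
\end{enumerate}
\end{theorem}

The algorithms are uniform in the rank. When the answer is positive, a
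conjugator or an isomorphism can then be found by search. We make no claim
about running times. A short argument at the end of the paper gives the
following.

\begin{corollary}\label{co:aut}
The conjugacy problem in $\Aut(F_n)$ is decidable for every $n$.
\end{corollary}

Many special cases of part (1) are known. They include fully irreducible
automorphisms (Sela \cite{S}, Los \cite{Los}), Dehn twists (Cohen and Lustig
\cite{CL}), linear growth (Krsti\'c, Lustig and Vogtmann \cite{KLV}),
atoroidal automorphisms (Dahmani \cite{D}), unipotent polynomial growth
(Feighn and Handel \cite{FH25}), and rank three (Dahmani, Francaviglia,
Martino and Touikan \cite{DFMT}). Lustig proposed a general solution in the
preprints \cite{Lus}. Part (2) is known for groups that are hyperbolic or
toral relatively hyperbolic \cite{S,DGr,DG11}.

The closest earlier work is that of Dahmani and Touikan \cite{DT21}. Using
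the canonical JSJ tree, they reduce part (1) to several problems about
mapping tori of polynomially growing automorphisms, chiefly a ``mixed
Whitehead problem'' and a congruence property. They treat these for
unipotent linear growth in \cite{DT23}. We follow their overall plan, with
two new ingredients.

The first is Theorem \ref{th:poly}, which contains the mixed Whitehead
problem for all polynomial growth. It strengthens that problem to one that
passes from a group to its vertex groups, so that one can induct on the
degree of growth. It is not necessary to find generators for the
automorphism groups met in the induction, but only their images in certain
polycyclic groups. The second is Proposition \ref{pr:rigid}, which lists the
isomorphisms between rigid relatively hyperbolic groups. The method of Dehn
fillings \cite{DG18,DT19} requires hypotheses on finite quotients of the
peripheral subgroups. We avoid them by combining the limiting argument of
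Bestvina and Paulin \cite{P} with the completeness theorem of first-order
logic.

\section{Patterns}\label{sc:patterns}

We write $\ad(g)$ for the map $x\mapsto gxg^{-1}$. A \emph{$G$--tree} is a
simplicial tree with a cocompact action of $G$ without inversions. We call
it \emph{acylindrical} if all sufficiently long segments have trivial
pointwise stabilizer. If $G$ is torsion-free, this implies that hyperbolic
elements have cyclic centralizers, and that distinct axes have bounded
intersection.

\begin{definition}
A \emph{fibration} of a group $G$ is a non-zero homomorphism
$\rho\co G\to\Z$ whose kernel $N$ is free of finite rank, possibly zero. A
\emph{fibered group} is a group with a fibration. It is specified by a basis
of $N$, an element $t$ with $G=N\rtimes\langle t\rangle$, the action of $t$,
and the integer $\rho(t)$. Let $\phi\in\Out(N)$ be the class of $\ad(t)$.

We say that $G$ is \emph{polynomial} if for some $d$ the cyclically reduced
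length of $\phi^m(g)$ is $O(m^d)$ for all $g\in N$. The least such integer
$d\geq0$ is the \emph{degree}. It is zero exactly when $\phi$ has finite
order. A group is \emph{small} if it is $\Z$, $\Z^2$, or the Klein bottle
group.
\end{definition}

By a theorem of Macura \cite{Mac}, quasi-isometric polynomial fibered groups
have the same degree. In particular the degree does not depend on the
fibration. Fibered groups have decidable conjugacy problem, uniformly
\cite{BMMV,BM}.

\begin{lemma}\label{lm:cyclic}
Let $G$ be fibered with $N$ non-abelian, and let $T$ be a minimal $G$--tree
with infinite cyclic edge stabilizers. Then $\rho$ restricts to a fibration
of each vertex stabilizer, whose kernel is a free factor of $N$.
\end{lemma}

\begin{proof}
We may assume $T$ has an edge. If the normal subgroup $N$ had a fixed point
it would act trivially, and so be cyclic. Hence $N$ acts minimally, and
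$T/N$ is finite because $N$ is finitely generated. Thus each edge stabilizer
has non-zero image under $\rho$, and meets $N$ trivially.
\end{proof}

The two parts of Theorem \ref{th:main} will be proved together. Each group
comes with a homomorphism $\chi$ to $\Z$. For part (1) we take $\chi=\rho$,
for part (2) we take $\chi=0$, and subgroups carry the restriction. A
\emph{$\chi$--isomorphism} is an isomorphism commuting with these maps.

\begin{definition}\label{def:pattern}
Fix a finite bipartite graph with vertex set $I\sqcup J$ and edge set $O$,
in which no vertex of $J$ is isolated. Multiple edges are allowed. A
\emph{pattern} $\Pat$ in $G$ consists of subgroups $H_i\leq G$ for $i\in I$
and elements $h_o\in G$ for $o\in O$. Let $\Pat'$ be a pattern in $G'$ on
the same graph. An \emph{equivalence} from $\Pat$ to $\Pat'$ is a
$\chi$--isomorphism $\alpha\co G\to G'$, together with elements
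$y_i,g_j\in G'$ for $i\in I$ and $j\in J$, such that
\begin{align*}
\theta_i&:=\ad(y_i^{-1})\circ\alpha|_{H_i}
   &&\text{maps $H_i$ onto $H_i'$, and}\\
z_o&:=h_o'^{-1}g_j^{-1}\alpha(h_o)\,y_i
   &&\text{lies in $H_i'$, for each edge $o$ joining $i$ to $j$.}
\end{align*}
Its \emph{signature} is the list $(\theta_i,z_o,\chi(y_i),\chi(g_j))$. The
set of signatures of all equivalences is denoted $\Sigma(\Pat,\Pat')$.
\end{definition}

Thus each $j$ names a tuple of cosets $h_oH_i$, and an equivalence carries
this tuple to the $g_j$--translate of the corresponding tuple in $G'$.

The composition of $(\alpha,y_i,g_j)$ with a subsequent equivalence
$(\alpha',y_i',g_j')$ is
$(\alpha'\alpha,\ \alpha'(y_i)y_i',\ \alpha'(g_j)g_j')$. Its signature is
\begin{equation}\label{eq:compose}
\bigl(\theta_i'\theta_i,\ z_o'\,\theta_i'(z_o),\ \chi(y_i)+\chi(y_i'),\
\chi(g_j)+\chi(g_j')\bigr).
\end{equation}

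A pattern is \emph{cyclic} if every $H_i$ is infinite cyclic. It is
\emph{small} if every $H_i$ is small and each $H_i\cong\Z^2$ is given a
\emph{direction}, that is, a maximal cyclic subgroup. For small patterns we
require the maps $\theta_i$ to preserve directions. The group $A_i$ of
permitted automorphisms of $H_i$ is then polycyclic. Identify $H_i'$ with
$H_i$ by some permitted isomorphism (if there is none, $\Sigma$ is empty).
By \eqref{eq:compose}, $\Sigma(\Pat,\Pat')$ is either empty or a coset of
$\Sigma(\Pat,\Pat)$ in the polycyclic group
\[
\prod_{i\in I}\bigl(H_i^{O_i}\rtimes A_i\bigr)\times\Z^{I\sqcup J},
\]
where $O_i$ is the set of edges at $i$. To \emph{compute} such a set is to
decide whether it is empty and, if not, to find one element and generators
for the subgroup. It suffices to express it as a finite union of computed
cosets.

In polycyclic groups one can compute intersections of subgroups, and images
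and preimages under homomorphisms \cite{BCRS}. Double cosets are separable
\cite{LW}, so one can decide whether two cosets meet. Hence these operations
can be performed on cosets as well.

\begin{remark}\label{rm:tuples}
Suppose that for each $j$ we are given non-empty tuples $(c_{jl})_l$ in $G$
and $(c'_{jl})_l$ in $G'$ of non-trivial elements. Form cyclic patterns with
a subgroup $\langle c_{jl}\rangle$, respectively $\langle c'_{jl}\rangle$,
for each pair $(j,l)$, joined to $j$ by one edge with $h_o=h_o'=1$. Impose
$\theta_{jl}(c_{jl})=c'_{jl}$ on $\Sigma$ and project. The result is the set
of vectors $(\chi(g_j))_j$ arising from $\chi$--isomorphisms $\alpha$ with
$\alpha(c_{jl})=g_jc'_{jl}g_j^{-1}$ for all $j,l$. Deciding whether this set
is empty is the mixed Whitehead problem.
\end{remark}

We begin by computing $\Sigma$ in degree zero.

\begin{lemma}\label{lm:small}
For small patterns in small groups, $\Sigma(\Pat,\Pat')$ is computable.
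\end{lemma}

\begin{proof}
This is clear if $I$ is empty. Otherwise, when $G\cong\Z^2$, any $H_i$
determines a direction in $G$ that $\alpha$ must respect. So in all cases
$\alpha$ ranges over an explicit coset of a polycyclic, virtually cyclic
group $A\leq\Aut(G)$, which contains the inner automorphisms. Identify $G'$
with $G$ by one member of this coset. The elements of $A$ restricting to a
permitted isomorphism $H_i\to H_i'$ form an explicit coset, possibly empty.
The triples $(\alpha,y_i,g_j)$ form a polycyclic group under composition,
and for each $o$ the pair $(z_o,\ad(y_i^{-1})\alpha)\in G\rtimes A$ composes
as in \eqref{eq:compose}. Each condition of Definition \ref{def:pattern}
therefore defines the preimage of a coset. Intersect these preimages and
take signatures.
\end{proof}

For the next lemma we use the extension of Whitehead's algorithm due to
Dahmani and Guirardel \cite[Theorem 8.1]{DG11}. Given two hyperbolic groups,
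each with a finite list of tuples, one can decide whether some isomorphism
takes each tuple to a conjugate of the corresponding one. One can also
compute generators for the group of automorphisms preserving each tuple up
to conjugacy. Recall too that centralizers of finite subsets of hyperbolic
groups have computable finite generating sets; see \cite[Section 2]{DG11}.
We need these facts only for virtually free groups.

\begin{lemma}\label{lm:central}
Let $G,G'$ have degree zero and not be small. Let $\Pat,\Pat'$ be small
patterns whose subgroups and directions all contain the center. Then
$\Sigma(\Pat,\Pat')$ is computable.
\end{lemma}

\begin{proof}
The center $Z$ of $G$ is infinite cyclic and $Q=G/Z$ is virtually free.
Given an isomorphism $Q\to Q'$, its lifts to $\chi$--isomorphisms $G\to G'$
are found by solving linear equations over $\Z$, once an isomorphism of
centers is chosen. In particular we can find generators for the group of
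lifts of the identity. The group $G$ is the fiber product of $Q$ and $\Z$
over $\Z/\rho(Z)$. Hence every automorphism of $Q$ preserving the map to
$\Z/\rho(Z)$ lifts, and the automorphisms that lift have finite index in
$\Aut(Q)$.

Since $Z\leq H_i$, the conditions of Definition \ref{def:pattern} can be
checked in $Q'$. So it suffices to express the set of liftable equivalences
between the image patterns as a computable finite union of cosets of a
finitely generated group. From now on we work in $Q$ and $Q'$, keeping the
same notation. Each $H_i$ is finite or two-ended. In the second case choose
$q$ so that the $q$th powers in $H_i$ and in $H_i'$ generate infinite cyclic
groups $\langle u_i\rangle$ and $\langle u_i'\rangle$.

For each finite $H_i$ choose values of $\theta_i$ and of the $z_o$ with
$o\in O_i$, and write the equations
\[
\alpha(c)=y_i\theta_i(c)y_i^{-1}\quad(c\in H_i),\qquad
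\alpha(h_o)=g_jh_o'z_oy_i^{-1}.
\]
For each infinite $H_i$ choose a sign $\nu$, and write
\[
\alpha(u_i)=y_iu_i'^{\,\nu}y_i^{-1},\qquad
\alpha(h_ou_ih_o^{-1})=g_jh_o'u_i'^{\,\nu}h_o'^{-1}g_j^{-1}.
\]
Every equivalence solves one of these finitely many systems. Let $B$ be the
group of solutions $(\alpha,y_i,g_j)$, with $\alpha$ an automorphism, when
$\Pat'=\Pat$ and all choices are trivial. The solutions of any of our
systems with $\alpha$ an isomorphism form a single coset of $B$, if there
are any.

Each equation has the form $\alpha(h)=xh'\tilde x^{-1}$, with $h,h'$ known
and $x,\tilde x$ among the unknowns $y_i,g_j$. Regard it as an edge from $x$
to $\tilde x$. A maximal forest eliminates all but one unknown $x$ in each
component. The other equations of that component then say that $\alpha$
takes a known tuple to the $x$--conjugate of a known tuple. By the results
quoted above we can decide solvability, find a solution, and find generators
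of $B$.

Let $B_0\leq B$ consist of the liftable equivalences. We claim that $B_0$
has finite index. If $H_i$ is infinite then the normalizer $M_i$ of
$\langle u_i\rangle$ is two-ended and contains $H_i$. For an element of $B$,
the map $\ad(y_i^{-1})\alpha$ fixes $u_i$ and preserves $M_i$, and
$z_o\in M_i$. Reducing modulo $\langle u_i\rangle$ and using
\eqref{eq:compose} gives a homomorphism from $B$ to a finite group. An
element in the kernel of all these homomorphisms is an equivalence. Since
liftability is also a finite index condition, the claim follows.

Membership in $B_0$ is decidable. Hence Schreier's method gives generators
of $B_0$ and a transversal in $B$. For each system it remains only to test
one solution from each coset of $B_0$.
\end{proof}

Next we show that signatures contain exactly the information needed to
assemble isomorphisms of vertex groups. Let $T$ be a $G$--tree and $T'$ a
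$G'$--tree, whose quotient graphs are identified with one graph $\Lambda$.
Lift each vertex $v$ and each geometric edge $\epsilon$ of $\Lambda$ to $T$,
keeping the names, and let $v',\epsilon'$ be lifts to $T'$. For each
half-edge $\eta=(\epsilon,v)$ choose $s_\eta\in G$ taking the corresponding
endpoint of $\epsilon$ to $v$, and choose $s_\eta'$ likewise. We arrange
that $s_\eta=s'_\eta=1$ along a maximal tree $\Lambda_0$ of the barycentric
subdivision of $\Lambda$.

Suppose also that we are given finitely many finite subtrees $K_j\subset T$,
each having an edge, and embeddings $\kappa_j\co K_j\to T'$ over $\Lambda$.
For each vertex or edge $a$ of $K_j$, choose $h_{ja}\in G$ and
$h'_{ja}\in G'$ taking the chosen lifts to $a$ and to $\kappa_j(a)$.

\begin{definition}
A \emph{global solution} consists of a $\chi$--isomorphism
$\alpha\co G\to G'$, an $\alpha$--equivariant isomorphism $f\co T\to T'$
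over $\Lambda$, and elements $y_\epsilon,g_j\in G'$ with
$f(\epsilon)=y_\epsilon\epsilon'$ and $f|_{K_j}=g_j\kappa_j$. It is an
equivalence between the patterns $(G_\epsilon,h_{je})$ and
$(G'_{\epsilon'},h'_{je})$, where $e$ runs over the edges of $K_j$. So it
has a signature $(\theta_\epsilon,z_{je},m_\epsilon,m_j)$, where
$m_\epsilon=\chi(y_\epsilon)$ and $m_j=\chi(g_j)$.

The \emph{local pattern} $\Pat_v$ in $G_v$ has a subgroup
$H_\eta=s_\eta G_\epsilon s_\eta^{-1}$ for each half-edge $\eta$ at $v$. Its
set $J$ consists of the pairs $(j,u)$ with $u$ a vertex of $K_j$ over $v$.
Each edge $e$ of $K_j$ at $u$, lying over $\eta$, contributes an edge
joining $\eta$ to $(j,u)$, with element
$h_{ju}^{-1}h_{je}s_\eta^{-1}\in G_v$. Define $\Pat'_v$ in the same way.
\end{definition}

\begin{lemma}\label{lm:glue}
Fix a vertex $v_0$ of $\Lambda$. A list
$(\theta_\epsilon,z_{je},m_\epsilon,m_j)$ is the signature of a global
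solution if and only if there are equivalences $(\alpha_v,y_\eta,g_{ju})$
from $\Pat_v$ to $\Pat'_v$, and integers $m_v$ with $m_{v_0}\in\chi(G')$,
such that
\begin{equation}\label{eq:match}
\begin{aligned}
\theta_\eta\circ\ad(s_\eta)&=\ad(s_\eta')\circ\theta_\epsilon,\\
z_{jue}&=s_\eta'z_{je}s_\eta'^{-1},\\
\chi(y_\eta)&=m_\epsilon-m_v+\chi(s_\eta)-\chi(s_\eta'),\\
\chi(g_{ju})&=m_j-m_v-\chi(h_{ju})+\chi(h'_{ju}).
\end{aligned}
\end{equation}
In particular, if the local patterns are small, with directions that agree
across edges, then the set of global signatures preserving these directions
can be computed from the sets $\Sigma(\Pat_v,\Pat_v')$.
\end{lemma}

\begin{proof}
Given a global solution, choose $y_v$ with $f(v)=y_vv'$ and put
$m_v=\chi(y_v)$. Define
\begin{equation}\label{eq:local}
\alpha_v=\ad(y_v^{-1})\alpha,\quad
y_\eta=y_v^{-1}\alpha(s_\eta)y_\epsilon s_\eta'^{-1},\quad
g_{ju}=y_v^{-1}\alpha(h_{ju})^{-1}g_jh'_{ju}.
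\end{equation}
These elements fix $v'$, and substitution gives \eqref{eq:match}.

Conversely, choose $y_{v_0}$ with $\chi(y_{v_0})=m_{v_0}$. Define the other
$y_v$ and the $y_\epsilon$ by requiring $y_\epsilon=y_vy_\eta$ along
$\Lambda_0$. By the third line of \eqref{eq:match}, their images under
$\chi$ are $m_v$ and $m_\epsilon$. Set
\[
\alpha|_{G_v}=\ad(y_v)\alpha_v,\qquad
\alpha|_{G_\epsilon}=\ad(y_\epsilon)\theta_\epsilon,\qquad
\alpha(s_\eta)=y_vy_\eta s_\eta'y_\epsilon^{-1}.
\]
The first line of \eqref{eq:match} says that $\alpha$ respects the
Bass--Serre presentation of $G$, and the third that it commutes with $\chi$.
The formulas $f(gv)=\alpha(g)y_vv'$ and
$f(g\epsilon)=\alpha(g)y_\epsilon\epsilon'$ define an equivariant map of
trees. It is bijective on the edges at each vertex, so it is an isomorphism.
As $\alpha$ is bijective on vertex stabilizers, $\alpha$ is an isomorphism
too.

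For each vertex $u$ of $K_j$, solve the last equation of \eqref{eq:local}
for $g_j$ and call the result $g_j^u$. Then $\chi(g_j^u)=m_j$. For an edge
$e$ of $K_j$ at $u$, the second line of \eqref{eq:match} reads
\[
z_{je}=h_{je}'^{-1}(g_j^u)^{-1}\alpha(h_{je})y_\epsilon .
\]
Hence $g_j^u$ takes the same value at both ends of $e$, and so is
independent of $u$. Since $z_{je}$ fixes $\epsilon'$, the same formula shows
that $f(e)=g_j\kappa_j(e)$.

Finally, \eqref{eq:match} involves the local equivalences only through their
signatures. For small patterns it defines a coset in a polycyclic group.
\end{proof}

\section{Finding and matching canonical trees}\label{sc:poly}

The trees in the next proposition are essentially known. For linear growth
see \cite{CL,AM,DT23}. For higher degree we adjust the splitting along
topmost edges used by Macura \cite{Mac}. In both cases the construction is a
version of the tree of cylinders of Guirardel and Levitt \cite{GL11}.

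\begin{proposition}\label{pr:tree}
Let $G$ be polynomial of degree $d\geq1$. One can compute a minimal
acylindrical $G$--tree $T(G)$ with the following properties.
\begin{enumerate}
\item Every isomorphism from $G$ to a polynomial fibered group $G'$ induces
an equivariant isomorphism $T(G)\to T(G')$.
\item Vertex stabilizers are fibered by $\rho$ and have degree less than
$d$. Every edge has an endpoint with non-cyclic stabilizer.
\item If $d\geq2$, edge stabilizers are infinite cyclic. If $d=1$, each edge
joins a \emph{black} vertex to a \emph{white} one. Stabilizers of edges and
white vertices are then small. The stabilizer of a black vertex is not
small, and its center fixes all incident edges.
\item To each elliptic infinite cyclic subgroup $H$ one can computably
assign a vertex $p(H)$ fixed by $H$, compatibly with the isomorphisms in
\textup{(1)}.
\end{enumerate}
\end{proposition}

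\begin{proof}
We construct a tree for $G_k=N\rtimes\langle t^k\rangle$, for a suitable
$k$, and then describe it intrinsically. The description will show that the
action extends to $G$ and that (1) holds. The action of $t$ is the unique
$\ad(t)$--equivariant automorphism of the $N$--tree. It is represented by an
automorphism of the finite quotient graph of free groups, and can be found
by search. From it we compute the quotient by $G$, with its fibered vertex
and edge groups. We write $N_v$ for the stabilizer of $v$ in $N$.

\emph{Suppose first that $d=1$.} Some power $\phi^k$ is a Dehn twist
\cite{KLV,BFH05}, and one can compute an efficient representative of it
\cite{CL}. This gives a minimal $G_k$--tree with the following properties.
The stabilizer of a vertex $v$ is $N_v\times\langle c_v\rangle$, where $N_v$
is non-abelian of finite rank, $\rho(c_v)=\rho(t^k)$, and $c_v$ fixes the
edges at $v$. Edge stabilizers in $N$ are maximal cyclic. The edges with a
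given stabilizer in $N$ form a finite segment, and the elements $c_v$ along
it are distinct. (The last statement holds because all twistors are
non-trivial and no two edges are positively bonded.)

Color the vertices black, and replace each such segment by the cone on its
vertex set, with a white cone point $w$. The stabilizer in $G_k$ of an edge
$vw$ is $N_w\times\langle c_v\rangle$. Distinct neighbors $w$ of $v$ have
distinct groups $N_w$, so an element of $G_k$ fixing two of them is a power
of $c_v$. If $v,v'$ are distinct neighbors of $w$, then
$\langle c_v\rangle\cap\langle c_{v'}\rangle=1$. So the tree is
acylindrical.

It follows that a non-trivial element of $G_k$ whose centralizer is not
virtually abelian is elliptic. Its centralizer fixes the center of its fixed
set, so the element is a power of a unique $c_v$. Thus black vertices
correspond to the commensurability classes of such cyclic subgroups. White
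vertices correspond to the commensurability classes of rank two abelian
intersections of black stabilizers, and adjacency is virtual containment.
This description is insensitive to finite index, and gives (1). The center
of $G_v$ normalizes each $N_w\leq N_v$, so it fixes $w$. Properties (2) and
(3) follow.

If a non-trivial subgroup of $H$ is central in a black stabilizer, let
$p(H)$ be that black vertex. Otherwise $H$ fixes at most one white vertex.
Let $p(H)$ be this vertex if it exists, and the unique fixed vertex if not.
To compute $p(H)$, find any fixed vertex. If it is black, work in its
virtually free quotient by the center. There one can decide whether the
image of $H$ is finite, and whether it is conjugate into the image of an
incident edge group. On reaching a white vertex, inspect its finitely many
neighbors.

\emph{Now suppose that $d\geq2$.} By \cite{FH18} we can compute a completely
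split relative train track map $\tau$ on a core graph, representing a power
$\phi^k$. In polynomial growth it has the following properties
\cite[Section 4]{FH11}. Vertices are fixed. Edges are ordered and oriented
so that $\tau(E)=E\cdot u_E$, where $u_E$ is trivial or a completely split
closed path in lower edges. The terms of a complete splitting are edges,
indivisible Nielsen paths, and exceptional paths. Terms of the last two
kinds cross only fixed and linear edges, and grow at most linearly. Every
circuit has a completely split iterate. Periodic Nielsen paths have period
one. Each indivisible Nielsen path has the form $Ew^m\bar E$ with $E$
linear, and each linear edge occurs in this way.

The degree of growth of a non-fixed edge $E$ exceeds by one the largest
degree of a term of $u_E$. Call $E$ a \emph{top edge} if its degree is $d$.
Then no $u_E$ crosses a top edge. Collapse the other edges in the universal
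cover, to obtain a minimal $G_k$--tree $S$. An element of $N$ is elliptic in
$S$ if and only if its conjugacy class grows with degree less than $d$. So
the family $\M$ of normalizers in $G$ of the non-trivial groups $N_v$ is
invariant under conjugation.

The stabilizer in $G_k$ of an edge of $S$ is generated by the lift $c$ of
$\tau$ that fixes the initial vertex of the corresponding top edge. Two
edges have commensurable stabilizers exactly when these initial vertices are
joined by a lift of a Nielsen path, possibly trivial. The stabilizers are
then equal. Nielsen paths cross no top edge, so the edges with stabilizer
$\langle c\rangle$ form a star in $S$, directed away from its center $v$.
The other vertices $w$ of the star have $N_w\neq1$, since $u_E$ is a
non-trivial closed path.

The commensurator of $\langle c\rangle$ in $N$ is the group of closed
Nielsen paths at the initial vertex, and it lies in $N_v$. It is trivial
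exactly when the component of that vertex in the fixed subgraph is a tree
containing the initial vertex of no linear edge. If it is trivial but
$N_v\neq1$, fold together the initial halves of the edges of the star, and
regard the new vertex as the center. Doing this for all stars gives $T(G)$.
Each non-trivial element fixes edges of at most one star, so the tree is
acylindrical.

This tree is determined by $\M$, as follows. Take a vertex for each member
of $\M$. Consider each commensurability class of infinite cyclic subgroups
represented in at least two members. If its commensurator is cyclic, add a
vertex and join it to these members. Otherwise the commensurator lies in
exactly one of them, which is joined to the others. Hence $G$ acts, and (2)
and (3) hold.

For (1) we must show that $\M$ does not depend on the fibration. Let $T'$
and $\M'$ come from a second fibration, also of degree $d$ by Macura's
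theorem, and let $M'\in\M'$. By Lemma \ref{lm:cyclic}, $M'$ is fibered by
$\rho$, with kernel a non-trivial free factor of $N$. By Macura's theorem
again, its degree is less than $d$. So $M'\cap N$ fixes a vertex of $T(G)$.
This vertex is unique, and is therefore fixed by $M'$. Thus each member of
$\M'$ lies in a member of $\M$, and conversely. Distinct members of one
family have cyclic intersection, so $\M=\M'$.

If $H$ fixes an edge, let $p(H)$ be the center of its star. Otherwise let
$p(H)$ be the unique fixed vertex. To tell which case holds, we test whether
a generator of $H$ is conjugate, in a vertex group containing it, into an
incident edge group. Since $\rho$ is injective on edge groups, this requires
finitely many instances of the conjugacy problem.
\end{proof}

The map $\tau$ exists for any $\phi$, and from it one reads off whether a
fibered group is polynomial, and its degree. If $G$ has degree zero and is
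not small, we let $T(G)$ be a single black vertex.

\begin{theorem}\label{th:poly}
For cyclic patterns in polynomial fibered groups, $\Sigma(\Pat,\Pat')$ is
computable.
\end{theorem}

\begin{proof}
We may assume that $G$ and $G'$ have the same degree $d$, and by Lemma
\ref{lm:small} that neither is small. We induct on $d$. An equivalence
induces an isomorphism $f\co T(G)\to T(G')$, so we may also assume that
$H_i$ is elliptic if and only if $H_i'$ is, and that $p(H_i)$ and $p(H_i')$
then have the same color if $d\leq1$. The plan is to convert the patterns
into finite subtrees and apply Lemma \ref{lm:glue}.

\emph{Elliptic subgroups.} For each elliptic $H_i$, attach equivariantly a
new edge $\sigma_i$ at $p(H_i)$, ending in a leaf. The edge and the leaf
have stabilizer $H_i$. If $p(H_i)$ is black, with center $Z$, we first
attach an intermediate edge and vertex with stabilizer $H_iZ$, and attach
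$\sigma_i$ there. Let $T$ be the enlarged tree, and construct $T'$ and
$\sigma_i'$ likewise. The map $f$ extends to $T$ by
$f(g\sigma_i)=\alpha(g)y_i\sigma_i'$. The condition $z_o\in H_i'$ becomes
\begin{equation}\label{eq:ell}
f(h_o\sigma_i)=g_jh_o'\sigma_i'.
\end{equation}

\emph{Hyperbolic subgroups.} Let $H_i=\langle c_i\rangle$ be hyperbolic.
Choose an oriented segment $\sigma_i$ of its axis with trivial stabilizer.
There are two possibilities for the generator $c_i'=\theta_i(c_i)$. Write
$f(\sigma_i)=y_i\sigma_i'$, where $\sigma_i'$ lies on the axis of $c_i'$.
Multiplying $y_i$ on the right by a power of $c_i'$ gives another
equivalence. Up to this operation there are finitely many possibilities for
$\sigma_i'$; fix one. Since $\sigma_i$ has trivial stabilizer, the equations
\begin{equation}\label{eq:axis}
f(\sigma_i)=y_i\sigma_i',\qquad f(c_i\sigma_i)=y_ic_i'\sigma_i'
\end{equation}
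imply that $\theta_i(c_i)=c_i'$. Similarly, $z_o=c_i'^{\,n_o}$ is then
equivalent to
\begin{equation}\label{eq:hyp}
f(h_o\sigma_i)=g_jh_o'c_i'^{\,n_o}\sigma_i'.
\end{equation}

\emph{Bounding the exponents.} Fix $j$. For each $o$ at $j$, let $L_o$ be
the axis of $h_o'c_i'h_o'^{-1}$ in the hyperbolic case, and the edge
$h_o'\sigma_i'$ in the elliptic case. The mutual distances of the segments
on the right of \eqref{eq:ell} and \eqref{eq:hyp} are known, because $f$ is
an isometry. If the sets $L_o$ are not all one line, then each axis among
them has bounded intersection with another $L_o$. This gives a computable
bound on every $n_o$ at $j$.

If they are all one line, the elements $h_o'c_i'h_o'^{-1}$ have a common
non-trivial power $b$. Replacing $g_j$ by $g_jb^m$ gives another
equivalence. Up to this operation one $n_o$ is bounded, and then the
distances bound the others.

The two operations just used are compositions with explicit
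self-equivalences of $\Pat'$. So it suffices to compute the signatures for
each of the finitely many remaining choices of $c_i'$, $\sigma_i'$ and
$n_o$. Indeed, $\Sigma(\Pat,\Pat')$ is the smallest coset that contains
these signatures, if there are any, and is invariant under the operations.

\emph{Gluing.} Fix such a choice. Fix also an identification of the quotient
graphs that respects colors and matches the new edges according to their
indices. Let $K_j$ be the convex hull of the segments $h_o\sigma_i$ with $o$
at $j$. For hyperbolic $H_i$, let $K_i$ be the convex hull of
$\sigma_i\cup c_i\sigma_i$. Equations \eqref{eq:ell}--\eqref{eq:hyp}
prescribe embeddings $\kappa_j,\kappa_i$ of these subtrees. If they do not
extend to embeddings over the quotient graph, discard the choice.

The equivalences in question are now exactly the global solutions, once the
elements $y_\epsilon$ of the other edges are forgotten. Here, for elliptic
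$H_i$, we conjugate $H_i$ and $H_i'$ and adjust the $h_o$ and $h_o'$ so that
$\sigma_i$ and $\sigma_i'$ are the chosen lifts. This changes signatures by
an explicit bijection. Every entry of the signature of an equivalence has
either been fixed already or is an entry of the global signature.

It remains to compute the sets $\Sigma(\Pat_v,\Pat_v')$. If $d\geq2$, the
local patterns are cyclic and the vertex groups have degree less than $d$,
so induction applies. If $d\leq1$, every edge with stabilizer $\Z^2$ has
exactly one black endpoint. Give it the direction containing the center of
that vertex group. All global solutions preserve these directions. Lemma
\ref{lm:central} applies at the black vertices, and Lemma \ref{lm:small} at
all the others.
\end{proof}

\section{Bounding and assembling isomorphisms}\label{sc:general}

Let $V$ be a finitely generated torsion-free group, hyperbolic relative to a
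finite list $\E$ of non-trivial finitely generated subgroups. A subgroup is
\emph{elementary} if it is cyclic or conjugate into a member of $\E$. Each
non-trivial elementary subgroup lies in a unique maximal one, which is
malnormal \cite{O}. A pair $g,h$ is \emph{non-elementary} if
$\langle g,h\rangle$ is.

\begin{definition}
The pair $(V,\E)$ is \emph{rigid} if $V$ is non-elementary and has no
non-trivial splitting over an elementary subgroup relative to $\E$.
\end{definition}

By \cite[Theorem 9.9]{GL15}, if $(V,\E)$ is rigid then $V$ has a fixed point
in every action on an $\mathbb R$--tree that has elementary arc stabilizers
and in which each member of $\E$ has a fixed point.

In the algorithms below, $(V,\E)$ is given by a finite generating set $S$
containing generators of each member of $\E$, a solution to the word
problem, and a finite set of \emph{relative relators}. These present $V$
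when taken together with all relations of the members of $\E$. We do not
need presentations of the members of $\E$.

Let $X$ be the cusped graph of Groves and Manning \cite[Section 3]{GM},
obtained from the Cayley graph by attaching a combinatorial horoball to each
coset of each member of $\E$. It is locally finite, its balls are
computable, and $V$ acts freely on its vertices, with finitely many orbits
at each depth. It is hyperbolic if and only if $V$ is hyperbolic relative to
$\E$. We use the four-point definition of $\delta$--hyperbolicity. An
element $g$ is then loxodromic whenever $d(x,g^2x)>d(x,gx)+2\delta$ for some
$x$, and every loxodromic element has a power satisfying this inequality.

\begin{lemma}\label{lm:constants}
There is a procedure that halts if and only if $V$ is hyperbolic relative to
$\E$. It then returns integers $\delta,C$ such that $X$ is
$\delta$--hyperbolic and
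\begin{equation}\label{eq:margulis}
d(x,y)\leq C\bigl(1+d(x,gx)+d(x,hx)+d(y,gy)+d(y,hy)\bigr)
\end{equation}
for all vertices $x,y$ and all non-elementary pairs $g,h$. The
non-elementary pairs can be enumerated.
\end{lemma}

\begin{proof}
Horoballs are uniformly hyperbolic, and become simply connected when loops
of length at most five are filled \cite{GM}. So $X$ becomes simply connected
when loops of a known length are filled. By Gromov's local-to-global
theorem, with explicit constants as in \cite[Appendix A]{Cou}, hyperbolicity
of $X$ can be certified by checking all balls of some sufficiently large
radius. Balls centered very deep in a horoball need no checking, and the
others fall into finitely many orbits. This finds $\delta$. A pair is
non-elementary exactly when it does not commute and generates a group
containing a loxodromic element. Such pairs can now be enumerated.

Recall the following standard estimate. Suppose two isometries move $x$ and
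$y$ by at most $D$, and $d(x,y)$ exceeds a universal multiple of
$D+\delta+1$. Then they act on the middle part of $[x,y]$ as translations,
up to an error depending only on $\delta$. So their commutator moves a
middle vertex $m$ by at most a computable constant $r=r(\delta)$.

Let $n\geq3$ bound the number of vertices in an $r$--ball centered at depth
at most $r$. Choose $C$ so that, if \eqref{eq:margulis} fails, the estimate
applies to all words of length at most $n$ in $g,h$. If $m$ has depth at
most $r$, then two of the elements $[g,h^l]$ with $0\leq l\leq n$ coincide.
So $g$ commutes with a non-zero power of $h$, and the pair is elementary. If
$m$ is deeper, then $[g,h]$ and its conjugates by $g$ and $h$ preserve the
horoball containing $m$. By malnormality the pair is again elementary.
\end{proof}

\begin{proposition}\label{pr:rigid}
There is a procedure that halts if and only if $(V,\E)$ is relatively
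hyperbolic and rigid. Given two rigid pairs, one can compute a finite set of
maps $S\to V'$ containing, up to conjugation in $V'$, the restriction of
every isomorphism $V\to V'$ that takes the conjugates of members of $\E$
onto those of $\E'$.
\end{proposition}

\begin{proof}
Run Lemma \ref{lm:constants} and wait for a non-elementary pair. For any
integers $\delta,C$ we define a first-order theory $\Th(\delta,C)$. It has a
sort for points and a sort for numbers, a distance function $d$, and a
function symbol for each element of $S^{\pm1}$. Write
$D(x)=\max_{s\in S}d(x,sx)$. The axioms are these.
\begin{itemize}
\item[(a)] The numbers satisfy the Presburger axioms for $(\Z,+,<,0,1)$. The
function $d$ is a $\delta$--hyperbolic metric. If $0\leq r\leq d(x,y)$, some
$z$ has $d(x,z)=r$ and $d(z,y)=d(x,y)-r$.
\item[(b)] The function symbols define an isometric action of $V$, and $D$
attains a minimum.
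\item[(c)] If $g$ lies in a member of $\E$, then
$d(x,g^2x)\leq d(x,gx)+2\delta$ for all $x$.
\item[(d)] Inequality \eqref{eq:margulis} holds for each non-elementary
pair.
\end{itemize}
These axioms can be enumerated.

\begin{claim}
If $(V,\E)$ is rigid, then for some integer $R$ the theory $\Th(\delta,C)$
proves the sentence $\exists x\ D(x)\leq R$.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise, by the completeness and compactness theorems, there is a model in
which the minimum $D_0=D(x_0)$ exceeds every ordinary integer. Consider the
points whose distance from $x_0$ is at most an ordinary multiple of $D_0$.
This set is $V$--invariant, and carries the real pseudometric
\[
\bar d(x,y)=\inf\{\,a/b : a,b\in\mathbb N,\ b>0,\ b\,d(x,y)\leq aD_0\,\}.
\]
Let $Y$ be the completion of the associated metric space. By (a), $Y$ is a
$0$--hyperbolic length space, hence an $\mathbb R$--tree. Every point of $Y$
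is moved at least distance $1$ by some element of $S$.

By (c), every element of a member of $\E$ is elliptic in $Y$. As these
groups are finitely generated, each has a fixed point. By (d), a
non-elementary pair cannot fix two distinct points of $Y$. A subgroup
containing no non-elementary pair is elementary, so arc stabilizers are
elementary. This contradicts the theorem of Guirardel and Levitt quoted
above.
\end{proof}

Suppose next that $(V,\E)$ is not rigid, and consider the tree of a
splitting. Its vertex set is a model of $\Th(0,100)$. Indeed, if
\eqref{eq:margulis} failed, then $[g,h]$ and its conjugates by $g$ and $h$
would fix a common edge, and the pair would be elementary by malnormality.
The same holds after any equivariant subdivision, and subdividing makes the
minimum of $D$ arbitrarily large. So no sentence as in the Claim is
provable. The required procedure is therefore to search for a proof of such
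a sentence from $\Th(0,100)$.

For the second statement, compute $\delta',C'$ for the cusped graph $X'$ of
$(V',\E')$, and find $R$ by searching through proofs from
$\Th(\delta',C')$. An isomorphism $\alpha$ as in the statement makes the
vertex set of $X'$ a model of this theory. So $\alpha(S)$ moves some vertex
$x$ by at most $R$. The depth of $x$ is at most $R$, since $V'$ preserves no
horoball. After conjugating $\alpha$, the vertex $x$ lies in a computable
finite set, and hence so does $\alpha(S)$.
\end{proof}

We now return to a fibered group $G$ with $N\neq1$. It is hyperbolic
relative to a finite, possibly empty, family of non-cyclic subgroups that
are fibered by $\rho$ and polynomial \cite{GauL,Gh,DL}. We call their
conjugates \emph{peripheral}. If $G$ is polynomial, the family is $\{G\}$.
The next definition describes the canonical JSJ tree by conditions that can
be certified.

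\begin{definition}\label{def:standard}
A $G$--tree is \emph{standard} if its vertex and edge stabilizers are
non-trivial and finitely generated, each edge joins an \emph{elementary
vertex} to a \emph{rigid vertex}, and the following hold.
\begin{enumerate}
\item The stabilizer of an elementary vertex is infinite cyclic, or is
fibered by $\rho$ and polynomial. If it is cyclic, the vertex has valence at
least two.
\item The stabilizer of a rigid vertex, with the list of incident edge
groups in the quotient graph of groups, is a relatively hyperbolic rigid
pair.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pr:standard}
A standard $G$--tree exists and can be computed. Every isomorphism $G\to G'$
of fibered groups induces an equivariant, type-preserving isomorphism
between any standard trees for $G$ and $G'$.
\end{proposition}

\begin{proof}
\emph{Existence.} If $G$ is polynomial, take a single elementary vertex.
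Otherwise we use that $G$ is one-ended. By \cite[Section 9]{GL17} and
\cite[Section 3]{GL15}, there is a minimal bipartite JSJ tree $T_0$ over
elementary subgroups relative to the peripheral ones. Vertices of one class
have maximal elementary stabilizers. The other stabilizers are
non-elementary and finitely generated. Each is either quadratically hanging
or elliptic in every splitting of this kind. In the latter case it is
hyperbolic relative to its incident edge groups and the peripheral subgroups
it contains.

There is no quadratically hanging vertex. For if there were, collapsing all
edges not incident to its orbit would give a tree with cyclic edge
stabilizers. By Lemma \ref{lm:cyclic}, a non-elementary surface group would
then be fibered, which is false.

If a peripheral subgroup is not a vertex stabilizer, attach it equivariantly
as a leaf at the vertex it fixes. The resulting tree is standard. Rigidity
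holds because a relative splitting of a vertex group refines the tree. Edge
groups are finitely generated because they are peripheral in finitely
generated relatively hyperbolic groups \cite[Proposition 2.29]{O}.

\emph{Invariance.} Let $T$ be any standard tree. By (2), the edge groups at
a rigid vertex form a malnormal family. So a non-trivial element fixes at
most one elementary vertex, and its centralizer then fixes that vertex. A
non-trivial element fixing no elementary vertex has cyclic centralizer.

We claim that every non-cyclic subgroup $P$ isomorphic to a polynomial
fibered group fixes an elementary vertex. In degree zero this holds because
$P$ has non-trivial center. In higher degree consider $T(P)$. By induction
each non-cyclic vertex group of $T(P)$ fixes an elementary vertex of $T$.
The cyclic ones do too, since each centralizes an edge group lying in a
non-cyclic one. Adjacent vertex groups intersect non-trivially, so all fix
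the same vertex, and therefore so does $P$.

Thus the non-cyclic elementary vertex groups are exactly the maximal
subgroups of this kind. In particular they are the peripheral subgroups, and
they do not depend on the fibration.

Call a subgroup \emph{universally elliptic} if it is elliptic in every
splitting over elementary subgroups relative to the peripheral ones. All
vertex groups of $T_0$ have this property, so $T_0$ maps equivariantly to
$T$. An edge of $T$ at a cyclic elementary vertex lies in the minimal
subtree, by (1) and (2). Its stabilizer therefore contains an edge group of
$T_0$, necessarily with finite index. The other edge groups of $T$ lie in
peripheral subgroups. So all edge groups of $T$ are universally elliptic,
and by rigidity so are the rigid vertex groups.

It follows that the rigid vertex groups are the maximal non-elementary
universally elliptic subgroups. The cyclic elementary vertex groups are the
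non-peripheral maximal elementary subgroups that meet two rigid vertex
groups non-trivially. Vertices of different types are adjacent exactly when
their groups meet non-trivially. This describes $T$ in terms of the abstract
group $G$.

\emph{Computation.} Using Tietze transformations, enumerate the finite
presentations of $G$ that have the shape of a Bass--Serre presentation. Such
a presentation has generators $S_v$ and relators $R_v$ for each vertex,
generators for each edge, and letters $s_\eta$ conjugating the latter to
elements of $S_v$. The letters $s_\eta$ are trivial along a maximal tree. We
do not assume that edge groups inject.

Add to $R_v$ all relations that hold in $G$ among the generators of each
incident edge. This does not change the group presented. The edge subgroups
of $G$ now inject into the vertex groups, since they inject into $G$. So we
have a genuine graph of groups. Its vertex groups are the subgroups
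$\langle S_v\rangle$ of $G$, and $R_v$ is a set of relative relators. Since
$G$ is finitely presented, a standard tree arises in this way.

Condition (1) can be certified by exhibiting suitable generators and
checking polynomial growth. Condition (2) can be certified by Proposition
\ref{pr:rigid}, using the word problem in $G$. Running these searches in
parallel finds a standard tree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
A presentation as a mapping torus can be found by search. So we must decide
whether two non-cyclic fibered groups $G,G'$ are $\chi$--isomorphic. Compute
standard trees, and fix one of the finitely many type-preserving
identifications of their quotient graphs. By Proposition \ref{pr:standard},
it suffices to decide whether there is a global solution, with no subtrees
$K_j$.

For each rigid vertex $v$, apply Proposition \ref{pr:rigid} in both
directions. Choose maps $a_v$ and $b_v$ from the two finite lists, sending
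generators of $G_v$ to words in $G'_{v'}$ and conversely. Keep only the
choices that pass the following tests.
\begin{enumerate}
\item[(i)] The maps $a_v,b_v$ respect the relative relators and $\chi$.
\item[(ii)] For each half-edge $\eta$ at $v$, the map $a_v$ sends the
generators of $H_\eta$ to non-trivial elements of some conjugate
$y_\eta H'_\eta y_\eta^{-1}$, and symmetrically for $b_v$.
\item[(iii)] Both compositions, formed by substitution, agree on generators
with inner automorphisms.
\end{enumerate}
These tests are decidable. For (ii), a non-trivial subgroup either contains
a loxodromic element or is conjugate into exactly one $H'_\eta$, and a
search reveals which. For (iii), apply \eqref{eq:margulis} to the image of a
non-elementary pair, at a base vertex and at its translate by the unknown
conjugator. This confines the conjugator to a computable finite set.

Fix elements $y_\eta$ as in (ii). If a global solution exists, then in
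\eqref{eq:local} we may choose $y_v$ so that $\alpha_v$ restricts to a
surviving $a_v$, with $b_v$ representing its inverse up to conjugation. Each
edge has exactly one rigid end, and $H'_\eta$ is its own normalizer there.
So we may also adjust $y_\epsilon$ so that the element $y_\eta$ at the rigid
end is the one we fixed.

The first line of \eqref{eq:match} now prescribes $\theta_\eta$ on the
generators of every edge group at every elementary vertex. By Theorem
\ref{th:poly} and Remark \ref{rm:tuples} (or Lemma \ref{lm:small} at cyclic
vertices), we can decide whether local equivalences with these values exist.
We can also compute the coset of possible vectors $(\chi(y_\eta))$. Discard
the choice if they do not exist at some vertex, or if the same test fails
for the maps $b_v$, with the roles of $G$ and $G'$ exchanged.

For a choice that remains, the prescribed values on each edge group come
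from a homomorphism. Together with (i), this shows that $a_v$ and $b_v$
extend to homomorphisms. By (iii) they are isomorphisms. By (ii) and
malnormality, $a_v$ maps $H_\eta$ onto $y_\eta H'_\eta y_\eta^{-1}$. Thus we
have local equivalences at the rigid vertices too. All that is left of
\eqref{eq:match} is its third line. This is a system of linear equations in
integers, some of which are confined to computed cosets, and its solvability
is decidable. By Lemma \ref{lm:glue}, a global solution exists if and only
if one of these finitely many systems is solvable.
\end{proof}

The result for $\Aut(F_n)$ follows by adding a free factor that every
conjugator must preserve.

\begin{proof}[Proof of Corollary \ref{co:aut}]
Fix $k>n$ and an automorphism $\Theta$ of $F_k$ whose outer class is fully
irreducible. We claim that $\Phi,\Psi\in\Aut(F_n)$ are conjugate if and only
if $\Phi*\Theta$ and $\Psi*\Theta$ are conjugate in $\Out(F_n*F_k)$. One
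direction is clear.

For the other, suppose that
$\beta(\Phi*\Theta)\beta^{-1}=\ad(g)(\Psi*\Theta)$. Both automorphisms
preserve the free splitting, so each of their attracting laminations
\cite{BFH00} is carried by $F_n$ or by $F_k$. Exactly one has free factor
support of rank $k$, and that support is $F_k$. Hence, after composing
$\beta$ with an inner automorphism, we have $\beta(F_k)=F_k$. Then $g$
normalizes $F_k$, so $g\in F_k$. In the quotient by the normal closure of
$F_k$, the map $\beta$ induces an automorphism of $F_n$ conjugating $\Phi$
to $\Psi$.
\end{proof}

\end{document}
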